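\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\begin{trivlist}
\item[\hskip \labelsep {\bfseries #1}]}{\hfill$\square$\end{trivlist}}
\newcommand{\one}{\mathbf 1}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\noindent
{\bf \Large A Lee--Yang theorem for Selberg correlation integrals and one-dimensional gases with convex repulsion}

\small
\begin{quote}
We prove that the generating function for the probability of exactly $n$ eigenvalues in an interval has only real zeros, for every $\beta$-ensemble on the line or the circle, with any $\beta>0$ and any weight. The number of eigenvalues in an interval is thus a sum of independent Bernoulli variables, as in the determinantal case $\beta=2$. This answers a question of Forrester and Lebowitz. The theorem holds for every one-dimensional gas with a convex repulsive pair potential, of any range and in any external field, and it extends to a zero free strip for all linear statistics of bounded variation. We deduce central and local limit theorems whose only hypothesis is a diverging variance, and results on the zeros of the polynomial Selberg correlation integrals. Further consequences are the analyticity of the pressure for long range convex repulsions, and Gaussian height fluctuations for the discrete Gaussian model throughout its rough phase.
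\end{quote}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

A $\beta$-ensemble on the real line is a probability measure proportional to
\begin{equation}\label{beta}
\prod_{1\le j<k\le N}|t_k-t_j|^{\beta}\prod_{l=1}^N d\mu(t_l),\qquad \beta>0 .
\end{equation}
The choice $d\mu=t^{\lambda_1}(1-t)^{\lambda_2}dt$ on $(0,1)$, with $\beta=2\lambda$, is the Selberg density. We write $\langle\cdot\rangle$ for averages, $n(J)$ for the number of the $t_l$ in an interval $J$, and $E_N(n;J)$ for the probability that $n(J)=n$.

For the Selberg density, Forrester and Rains \cite{FR12} completed a programme of Davis \cite{Da72} by solving the connection problem for the Fuchsian system satisfied by
\begin{equation}\label{Iq}
I_q^{(\alpha)}(x)=\binom Nq\int_{(0,x)^q\times(x,1)^{N-q}}
\prod_{l=1}^N t_l^{\lambda_1}(1-t_l)^{\lambda_2}|x-t_l|^{\alpha-1}
\prod_{j<k}|t_k-t_j|^{2\lambda}\,d\mathbf t .
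\end{equation}
The case $\alpha=1$ gives power series for the probabilities $E_N(q;(0,x))$. They also computed the polynomials
\begin{equation}\label{poly}
\Big\langle\prod_{l=1}^N(x-t_l)^\nu\Big\rangle,\qquad \nu\in\mathbb Z^+,
\end{equation}
and observed numerically that the zeros lie on $N$ curves, each carrying a real zero when $\nu$ is odd.

Our concern is the structure of the whole sequence $\{E_N(n;J)\}$, as seen through
\begin{equation}\label{Xi}
\Xi_N(z;J)=\sum_{n=0}^N E_N(n;J)z^n .
\end{equation}
For $\beta=2$ this is the Fredholm determinant of a Hermitian kernel, so its zeros are real. Much of the theory of counting statistics follows from this one fact, including the central limit theorem of Costin and Lebowitz \cite{CL95} and the local limit theorem of Forrester and Lebowitz \cite{FL14}. The question of whether the zeros are real for general $\beta$ was raised in \cite[\S4]{FL14}. The evidence available there was a computation of Kargin \cite{Ka14} for $\beta=4$, and for the bulk scaled GOE even the unimodality of the probabilities was left unproved. For general $\beta$ there are now precise asymptotic results for special or regular weights (see e.g.~\cite{Ki08,BMP22,BSZ26,CMNN26}), but these do not locate the zeros.

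We will show that the zeros are real for all $\beta$ and all $\mu$. It turns out that only one property of the logarithm is responsible. Let $X\subset\mathbb R$ be a Borel set. Call a real, symmetric, measurable function $U(s,t)$ of distinct $s,t\in X$ a \emph{convex repulsion} if
\begin{equation}\label{K}
U(a,c)+U(b,d)\le\min\big\{U(a,b)+U(c,d),\ U(a,d)+U(b,c)\big\}
\quad\text{for } a<b<c<d .
\end{equation}
These are the inequalities of Kalmanson \cite{Ka75}, applied to $-U$. They hold for $U=v(|s-t|)$ whenever $v$ is convex and non-increasing on $(0,\infty)$. This covers the log-gas, the Riesz gases $v=\beta r^{-p}$ $(p>0)$ and $v=-\beta r^{p}$ $(0<p\le1)$, and the Yukawa gas. The inequalities are unaffected by one-body terms and by increasing changes of variable, so by stereographic projection the circular $\beta$-ensembles are covered too, with $J$ an arc. In place of (\ref{beta}) we consider the probability measure proportional to
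\begin{equation}\label{gas}
\prod_{1\le j<k\le N}e^{-U(t_j,t_k)}\prod_{l=1}^Nd\mu(t_l),\qquad t_1<\dots<t_N .
\end{equation}
Here $\mu$ is any $\sigma$-finite measure on $X$ for which the total mass of (\ref{gas}) is finite and nonzero.

\begin{theorem}\label{T1}
For every convex repulsion $U$, every $\mu$ and $N$, and every interval $J$, all zeros of $\Xi_N(z;J)$ lie in $(-\infty,0]$. For the $\beta$-ensembles {\rm(\ref{beta})} the nonzero zeros are simple.
\end{theorem}

There is an extension to other linear statistics. For $g:X\to\mathbb R$ define the cyclic variation
$$
V(g)=\sup\sum_{j=1}^m|g(s_{j+1})-g(s_j)|,
$$
where the supremum is over all $s_1<\dots<s_m$ in $X$, with $s_{m+1}:=s_1$.

\begin{theorem}\label{T2}
In the same setting, let $V(g)<\infty$. Then
\begin{equation}\label{strip}
\Big\langle\exp\Big(\zeta\sum_{l=1}^Ng(t_l)\Big)\Big\rangle\ne0
\qquad\text{whenever}\qquad |\Im\zeta|\,V(g)<2\pi .
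\end{equation}
\end{theorem}

Since $V(\one_J)\le2$, the first assertion of Theorem \ref{T1} is the case $g=\one_J$. The same case shows that the constant $2\pi$ cannot be increased.

In statistical mechanics, reality of the Yang--Lee zeros \cite{YL52} is known for hard rods \cite{HH63}, monomer-dimer systems \cite{HL72}, hard core gases on claw-free graphs \cite{CS07}, and certain antiferromagnets \cite{LRS12}. We do not know of an earlier theorem for general convex potentials.

The proof is given in Section 2. It is carried out for measures $\mu$ of finite support, in three steps.
\begin{enumerate}
\item For products of Vandermonde determinants, and so for integer $\beta$, total positivity shows that the polynomials (\ref{Xi}) for growing $J$ form a Sturm sequence.
\item The partition function satisfies linear differential equations in $\beta$ and in the positions of the atoms of $\mu$. They give a maximum principle, by which no zero can leave the real axis as $\beta$ decreases.
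\item Every convex repulsion is a limit of sums of logarithmic potentials, each taken in its own coordinate.
\end{enumerate}
Section 3 contains the applications, to limit theorems, to the functions (\ref{Iq}) and (\ref{poly}), and to two problems in statistical mechanics.

\section{Location of the zeros}

\subsection{Lattice gases}

By a \emph{weight} we mean a strictly positive function $W(S)$ of the $N$-element subsets $S$ of $\{1,\dots,M\}$. Put
$$
Z_W(\zeta)=\sum_{|S|=N}W(S)\exp\sum_{j\in S}\zeta_j,\qquad \zeta\in\mathbb C^M .
$$
We call $W$ a \emph{Lee--Yang weight} if
\begin{equation}\label{LY}
Z_W(u+i\theta\one_J)\ne0\qquad\text{for all }u\in\mathbb R^M,\ |\theta|<\pi,\text{ and all intervals }J .
\end{equation}
With $y^S=\prod_{j\in S}y_j$, this says that for all positive $y_j$ the zeros of $\sum_SW(S)y^Sz^{|S\cap J|}$ lie in $(-\infty,0]$. The property is unaffected by positive one-body factors $y^S$. By Hurwitz's theorem it passes to any weight which is a limit of Lee--Yang weights.

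Let $P,Q$ be disjoint sets of sites with $|P|\le N\le M-|Q|$. Filling $P$ and emptying $Q$ gives the weight $S\mapsto W(S\cup P)$ on the remaining sites. We call it a \emph{reduction} of $W$, and a proper one if $P\cup Q\neq\emptyset$. Letting $u_j\to+\infty$ on $P$ and $u_j\to-\infty$ on $Q$, we see from Hurwitz's theorem that reductions of Lee--Yang weights are Lee--Yang weights. Conversely, the reductions control the behaviour for large $u$.

\begin{proposition}\label{Pc}
Let weights $W_n$ converge to a weight $W$, let $\theta_n\to\theta\in(-\pi,\pi)$, and let $u_n\in\mathbb R^M$. Suppose that for some interval $J$
$$
Z_{W_n}(u_n+i\theta_n\one_J)/Z_{W_n}(u_n)\to0 .
$$
Then some reduction of $W$ is not a Lee--Yang weight. If $\{u_n\}$ is unbounded modulo constant vectors, this reduction can be chosen proper.
\end{proposition}

\begin{proof}
Necessarily $N\ge1$. Adding a constant vector to $u_n$ does not change the ratio, so we may take the $N$-th largest entry of $u_n$ to be zero. Pass to a subsequence along which every entry converges in $[-\infty,\infty]$, with at least one infinite limit in the unbounded case. Let $P$ and $Q$ be the sets of sites with limit $+\infty$ and $-\infty$ respectively. Then $|P|<N\le M-|Q|$. Let $W'$ be the corresponding reduction and $u$ the vector of finite limits. After division by $\exp\sum_{j\in P}u_{n,j}$, the denominator tends to $Z_{W'}(u)>0$ and the numerator tends to $e^{i\theta|P\cap J|}Z_{W'}(u+i\theta\one_J)$. The latter must therefore vanish.
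\end{proof}

For $x=(x_1<\dots<x_M)$ we write $\Delta(x_S)=\prod_{j<k,\ j,k\in S}(x_k-x_j)$.

\subsection{Integer exponents}

The numbers $\Delta(x_S)$ are the maximal minors of the $N\times M$ matrix $[x_k^{j-1}]$. We will use the following theorem of Rhoades and Skandera \cite{RS05}, in the form given by Lam \cite[\S3]{La15}.

\begin{quote}
Let the maximal minors $p_S$ of a real $N\times M$ matrix be nonnegative. Let $K,D$ be disjoint sets of sites with $2|K|+|D|=2N$. There are numbers $f_\tau\ge0$, indexed by the noncrossing perfect matchings $\tau$ of $D$, such that for all $N$-element sets $S,S'$ with $S\cap S'=K$ and $S\triangle S'=D$,
\begin{equation}\label{TL}
p_Sp_{S'}=\sum_\tau f_\tau\,\one[\text{each pair of $\tau$ joins $S\setminus S'$ to $S'\setminus S$}] .
\end{equation}
\end{quote}
The formula arises by writing the minors as dimer partition functions of a planar graph and superimposing two dimer configurations.

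\begin{proposition}\label{Pint}
Let $x^{(1)},\dots,x^{(r)}$ $(r\ge1)$ be increasing $M$-tuples. Then $W(S)=\prod_{l=1}^r\Delta(x^{(l)}_S)$ is a Lee--Yang weight.
\end{proposition}

\begin{proof}
We may assume $0<N<M$. Let $F(y)=\sum_SW(S)y^S$, and denote partial derivatives by subscripts. Regard the sites as lying on a circle, so that two sites $a<b$ cut the others into two (possibly empty) arcs. We first show that for real $y$
\begin{equation}\label{Ray}
F_aF_b-FF_{ab}>0\quad\text{if $y_j<0$ on one arc and $y_j>0$ on the other.}
\end{equation}
(The left side is the Rayleigh difference of the theory of stable polynomials \cite{Br07}.)

Given a pair $(S,S')$, put $K=S\cap S'$ and $D=S\triangle S'$. Put $s_j=1$ on $S\setminus S'$ and $s_j=-1$ on $S'\setminus S$. Since $F$ is affine in each variable,
$$
F_aF_b-FF_{ab}=-\frac12\sum_{(S,S'):\,a,b\in D}s_as_b\,W(S)W(S')\,(y^K)^2\,y^{D\setminus\{a,b\}} .
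$$
Fix $K$ and $D=\{d_1<\dots<d_{2m}\}$, with $a=d_p$ and $b=d_q$, and set $\eta_k=(-1)^ks_{d_k}$. The sign of $y^{D\setminus\{a,b\}}$ is $(-1)^{q-p-1}$, whichever arc is the negative one. The terms with this $K$ and $D$ therefore add up to a positive multiple of
\begin{equation}\label{eta}
\sum\eta_p\eta_q\,W(S)W(S') .
\end{equation}
A noncrossing matching joins $d_k$ to $d_l$ only when $k-l$ is odd. So the indicator in (\ref{TL}) says that $\eta$ is constant on each pair of $\tau$, and this condition itself forces $|S|=|S'|$. Multiplying $r$ copies of (\ref{TL}), we find that (\ref{eta}) is a nonnegative combination of sums $\sum\eta_p\eta_q$, each taken over all $\eta\in\{\pm1\}^{2m}$ that are constant on the blocks of some partition. Such a sum is positive if $p,q$ share a block, and zero otherwise. Hence (\ref{eta}) is nonnegative. It is positive for $D=\{a,b\}$, and (\ref{Ray}) follows.

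From here on we use only (\ref{Ray}) and the positivity of $W$. Both are invariant under cyclic relabelling, so it is enough to treat $J=\{1,\dots,k\}$ with $0<k<M$. Fix positive $y_j$ and put
$$
G_j(z)=F(zy_1,\dots,zy_j,y_{j+1},\dots,y_M),\qquad j=0,\dots,M .
$$
Suppose that $G_j(z)=0$ with $z<0$ and $0<j<M$. With derivatives taken at the point $(zy_1,\dots,zy_j,y_{j+1},\dots,y_M)$ we then have
$$
G_{j-1}(z)=(1-z)y_jF_j,\qquad G_{j+1}(z)=(z-1)y_{j+1}F_{j+1}.
$$
At this point $F=0$, so (\ref{Ray}) gives $F_1F_{j+1}>0$, and also $F_1F_j>0$ if $j>1$. In either case $F_jF_{j+1}>0$, and thus
$$
G_{j-1}(z)G_{j+1}(z)<0 .
$$
Moreover $G_0$ is a positive constant. Consequently, as $z$ moves along the negative axis, the number of sign changes in $G_0(z),\dots,G_k(z)$ can alter only at a zero of $G_k$, and there by at most one.

Now $G_j$ has nonnegative coefficients, degree $d_j^+=\min(N,j)$, and a zero of order $d_j^-=\max(0,N-M+j)$ at the origin. Both $d^\pm_j$ start from $0$ and increase in steps of $0$ or $1$. The number of sign changes is therefore $d_k^+$ near $-\infty$ and $d_k^-$ near $0$. So $G_k$ has at least $d_k^+-d_k^-$ negative zeros, which accounts for all its nonzero zeros.
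\end{proof}

\subsection{A maximum principle in the exponent}

Put
$$
L_{jk}=\log|x_j-x_k|,\qquad \Lambda(x)=1+\sum_{j<k}L_{jk}^2 .
$$
The sublevel sets of $\Lambda$ in the space of increasing $M$-tuples are compact modulo translations. The following inequality is what singles out the direction of decreasing $\beta$.

\begin{proposition}\label{Pq}
There is a constant $C_M$ with the following property. Let $A$ be a real symmetric $M\times M$ matrix with zero diagonal and zero row sums, which is positive semidefinite on a hyperplane $\{v:\ell\cdot v=0\}$ of $\mathbb R^M$. Suppose that for some increasing $x$ and some real $r$
\begin{equation}\label{force}
\sum_{k\ne j}\frac{A_{jk}}{x_j-x_k}=r\,\frac{\partial\Lambda}{\partial x_j}\qquad(j=1,\dots,M).
\end{equation}
Then $\sum_{j<k}A_{jk}L_{jk}\le C_M|r|\,\Lambda(x)$.
\end{proposition}

\begin{proof}
Regard $A$ as a complex bilinear form. For $w\in\mathbb C$ other than the $x_j$, let $f$ be the vector with entries $f_j=1/(w-x_j)$. Choose $|\omega|=1$ so that $v=\Re(\omega f)$ satisfies $\ell\cdot v=0$. Then $0\le 2A(v,v)=A(f,\bar f)+\Re\big(\omega^2A(f,f)\big)$, and so
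\begin{equation}\label{pt}
-A(f,\bar f)\le|A(f,f)| .
\end{equation}
For $j\ne k$, the mean of $f_j\bar f_k$ over the circle $|w-x_j|=\rho$ is $\rho^{-2}$ if $\rho>|x_j-x_k|$, and zero if $\rho<|x_j-x_k|$. Hence
$$
\int_{|w|<R}f_j\bar f_k\,d^2w=2\pi(\log R-L_{jk})+o(1),\qquad R\to\infty .
$$
Since $A_{jj}=0$ and $\sum_{j,k}A_{jk}=0$, integration of (\ref{pt}) gives
\begin{equation}\label{int}
4\pi\sum_{j<k}A_{jk}L_{jk}\le\int_{\mathbb C}|A(f,f)|\,d^2w .
\end{equation}
Using the identity $f_jf_k=(f_j-f_k)/(x_j-x_k)$ twice, together with (\ref{force}), we obtain
$$
A(f,f)=2r\sum_jf_j\frac{\partial\Lambda}{\partial x_j}=4r\sum_{j<k}L_{jk}f_jf_k .
$$
If $r=0$ we are done. Otherwise, comparing coefficients of $w^{-2}$ at infinity shows that $\sum_{j<k}L_{jk}=0$. Translate so that $x_1=0$. With $C$ an absolute constant,
$$
\int_{|w|<2x_M}|f_jf_k|\,d^2w\le C(1+L_{1M}-L_{jk}),\qquad
\int_{|w|>2x_M}|f_jf_k-w^{-2}|\,d^2w\le C .
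$$
The right side of (\ref{int}) is therefore at most $4C|r|\sum_{j<k}|L_{jk}|(2+L_{1M}-L_{jk})$. As each $|L_{jk}|\le\Lambda^{1/2}$, the result follows.
\end{proof}

The next result is in the spirit of de Bruijn's theorem \cite{dB50} on the motion of zeros under a heat flow. Its hypothesis is needed for all positions $x$ at once.

\begin{proposition}\label{Pmax}
Let $c$ be a weight and $\beta_0>0$. Suppose that $c(S)\Delta(x_S)^{\beta}$ is a Lee--Yang weight for every increasing $x$ when $\beta=\beta_0$. Then the same is true for all $0<\beta<\beta_0$.
\end{proposition}

\begin{proof}
We use induction on $M$, the cases $N=0$ and $N=M$ being trivial. Up to positive constants and one-body factors, a reduction of $c\Delta^\beta$ is $c'\Delta^\beta$, where $c'$ is the corresponding reduction of $c$. So $c'$ satisfies the hypothesis. By induction, all proper reductions of $c\Delta^\beta$ are Lee--Yang weights for $0<\beta\le\beta_0$.

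Write
$$
Z(\zeta,x,\beta)=\sum_Sc(S)\Delta(x_S)^\beta\exp\sum_{j\in S}\zeta_j,\qquad
\partial_j=\frac{\partial}{\partial\zeta_j}.
$$
Term by term, and for arbitrary complex coefficients $c(S)$, we have
\begin{equation}\label{pde}
\partial_j^2Z=\partial_jZ,\quad \sum_j\partial_jZ=NZ,\quad
\frac{\partial Z}{\partial x_j}=\beta\sum_{k\ne j}\frac{\partial_j\partial_kZ}{x_j-x_k},\quad
\frac{\partial Z}{\partial\beta}=\sum_{j<k}L_{jk}\,\partial_j\partial_kZ .
\end{equation}

\medskip\noindent
\emph{An extremal zero.} Suppose that for some interval $J$ the equation
\begin{equation}\label{zero}
Z(u+i\theta\one_J,x,\beta)=0
\end{equation}
has a real solution with $\beta=\beta_1\in(0,\beta_0)$ and $|\theta|<\pi$. By conjugation we may take $\theta>0$. Fix $\gamma>C_M/\beta_1$ and put
$$
\psi(x,\beta)=\epsilon\,e^{-\gamma\beta}\Lambda(x),
$$
with $\epsilon>0$ so small that $\theta+\psi<\pi$ at this solution. Let $\tau<\pi$ be the infimum of $\theta+\psi(x,\beta)$ over all real solutions of (\ref{zero}) with $\theta\ge0$ and $\beta_1\le\beta\le\beta_0$.

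Along a minimizing sequence $\Lambda(x)$ is bounded. So after translating $x$ and passing to a subsequence, $(\theta,x,\beta)$ converges. By Proposition \ref{Pc} and the induction hypothesis, $u$ stays bounded modulo constant vectors. The infimum is therefore attained, at $(u_*,\theta_*,x_*,\beta_*)$ say. We have $\theta_*>0$ because $Z>0$ for real $\zeta$, and $\beta_*<\beta_0$ by hypothesis. Consider the analytic function
$$
H(\xi;u,x,\beta)=Z\big(u+(\xi+i\tau-i\psi(x,\beta))\one_J,\,x,\,\beta\big).
$$
By minimality, with $\Re\xi$ absorbed into $u$, it has these two properties.
\begin{itemize}
\item[(i)] $H(\xi;u_*,x_*,\beta_*)$ has a zero of some finite order $m\ge1$ at $\xi=0$.
\item[(ii)] $H\ne0$ for small $\xi$ with $\Im\xi<0$, and real $(u,x,\beta)$ near $(u_*,x_*,\beta_*)$ with $\beta\ge\beta_*$.
\end{itemize}
We will derive a contradiction from (i), (ii) and (\ref{pde}) alone.

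\medskip\noindent
\emph{Reduction to a simple zero.} By the Weierstrass preparation theorem, locally $H=E\prod_{j=1}^m(\xi-\xi_j)$ with $E$ analytic and nonzero. For the parameters in (ii) we have $\Im\xi_j\ge0$. Choose a real $b>\sup|\partial_\xi E/E|$. Then for $\Im\xi<0$,
$$
\Im\Big(\frac{\partial_\xi H}{H}+ib\Big)>\sum_j\Im\frac1{\xi-\xi_j}>0 .
$$
So if $m>1$, the function $\partial_\xi H+ibH$ satisfies (ii), and satisfies (i) with $m-1$ in place of $m$. It is obtained from $H$ by multiplying $c(S)$ by $|S\cap J|+ib$, which preserves (\ref{pde}). Repeating this, and then multiplying by a complex constant, we may assume that $m=1$ and that $\partial_\xi H=1$ at the extremal point.

\medskip\noindent
\emph{The contradiction.} The zero is now an analytic function $\xi_0(u,x,\beta)$. It vanishes at the extremal point, and $\Im\xi_0\ge0$ for the parameters in (ii). All derivatives below are taken at the extremal point. Put
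$$
\ell_j=\partial_jZ,\qquad A_{jk}=-\Im\,\partial_j\partial_kZ .
$$
Since $\partial\xi_0/\partial u_j=-\ell_j$ and $\Im\xi_0$ has a minimum, $\ell$ is real. It is nonzero because $\sum_{j\in J}\ell_j=1$. The first two equations of (\ref{pde}) then show that $A$ has zero diagonal and zero row sums. If $v$ is real and $\ell\cdot v=0$, the first derivative of $\xi_0$ along $u_*+sv$ vanishes, and the second equals $-\sum v_jv_k\partial_j\partial_kZ$. Hence $A(v,v)\ge0$.

Next,
$$
\frac{\partial\xi_0}{\partial x_j}=-\frac{\partial Z}{\partial x_j}+i\frac{\partial\psi}{\partial x_j},
\qquad
\frac{\partial\xi_0}{\partial\beta}=-\frac{\partial Z}{\partial\beta}-i\gamma\psi .
$$
The first has zero imaginary part and the second has nonnegative imaginary part. By the last two equations of (\ref{pde}) this means
$$
\sum_{k\ne j}\frac{A_{jk}}{x_j-x_k}=-\frac{\psi}{\beta_*\Lambda}\frac{\partial\Lambda}{\partial x_j},
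\qquad \sum_{j<k}A_{jk}L_{jk}\ge\gamma\psi .
$$
Proposition \ref{Pq} now gives $\gamma\psi\le C_M\psi/\beta_*\le C_M\psi/\beta_1$, contrary to the choice of $\gamma$.
\end{proof}

Start from Proposition \ref{Pint}, in which factors may be repeated. Apply Proposition \ref{Pmax} to one coordinate $x^{(l)}$ at a time, with the other factors playing the role of $c$. We conclude that
\begin{equation}\label{prod}
\prod_{l=1}^r\Delta(x^{(l)}_S)^{\beta_l}\quad\text{is a Lee--Yang weight for all increasing $x^{(l)}$ and all $\beta_l>0$.}
\end{equation}

\subsection{Convex repulsions}

\begin{proposition}\label{Pconv}
If $U$ is a convex repulsion on $\{1,\dots,M\}$, then $W(S)=\exp\big(-\sum_{j<k,\ j,k\in S}U_{jk}\big)$ is a Lee--Yang weight. Moreover $Z_W(u+i\theta)\ne0$ for all $u,\theta\in\mathbb R^M$ with $V(\theta)<2\pi$.
\end{proposition}

\begin{proof}
We first recall the decomposition of $U$ into intervals (cf.~\cite{CF98}). Subtracting one-body terms, we may assume $U_{jM}=0$ for all $j<M$. Put $U_{0k}=0$, and for $I=\{j,\dots,k\}$ with $1\le j<k<M$ let
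$$
\kappa_I=U_{jk}-U_{j-1,k}-U_{j,k+1}+U_{j-1,k+1}.
$$
By telescoping, $U_{jk}=\sum_{I\ni j,k}\kappa_I$, and so
$$
W(S)=\prod_I\exp\Big(-\kappa_I\binom{|S\cap I|}2\Big).
$$
For $j>1$, (\ref{K}) applied to $(j-1,j,k,k+1)$ gives $\kappa_I\ge0$. For $j=1$ and $k<M-1$ the same follows from the quadruple $(1,k,k+1,M)$. The remaining factor, for $I=\{1,\dots,M-1\}$, depends only on whether $M\in S$. It is thus a one-body factor, up to a constant.

For each $I$ other than this last one, choose $x^{(I)}$ with gaps $x_{j+1}-x_j=e^{-\kappa_I/\epsilon}$ when $j,j+1\in I$, and with all other gaps equal to $1$. As $\epsilon\to0^+$,
$$
\Delta(x^{(I)}_S)^\epsilon\to\exp\Big(-\kappa_I\binom{|S\cap I|}2\Big).
$$
The first assertion thus follows from (\ref{prod}).

For the second we use a convexity argument familiar from the theory of coamoebas. Let
$$
\Omega=\Big\{\theta\in\mathbb R^M:\ \inf_{u\in\mathbb R^M}|Z_W(u+i\theta)|/Z_W(u)>0\Big\}.
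$$
This set is open, because the ratio is Lipschitz in $\theta$ uniformly in $u$. It is invariant under addition of constant vectors. By Proposition \ref{Pc} it contains $a\one_J$ for all $|a|<\pi$ and all intervals $J$. Taking complements, the same holds for all arcs $J$ of the circle of sites. All these vectors lie in the connected component $\Omega_0$ of the origin.

Bochner's tube theorem \cite[Thm.~2.5.10]{Ho90} states that a function holomorphic on the tube over a connected open set extends holomorphically to the tube over its convex hull. Applied to $1/Z_W$, it shows that $Z_W(u+i\theta)\ne0$ for $\theta$ in the convex hull of $\Omega_0$. Finally, splitting each superlevel set of a given $\theta$ into arcs gives
$$
\theta=\min_j\theta_j+\sum_Ja_J\one_J,\qquad a_J\ge0,\qquad 2\sum_Ja_J=V(\theta).
$$
So the convex hull contains every $\theta$ with $V(\theta)<2\pi$.
\end{proof}

\subsection{Proofs of Theorems \ref{T1} and \ref{T2}}

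\begin{proof}[Proof of Theorem \ref{T2}]
For $\mu$ of finite support this is Proposition \ref{Pconv}. In general write $d\mu=\rho\,d\mu_0$, with $\rho>0$ and $\mu_0$ a probability measure. Let $s_1,s_2,\dots$ be independent samples from $\mu_0$, and let $\langle\cdot\rangle_M$ refer to (\ref{gas}) with the measure $\sum_{j\le M}\rho(s_j)\delta_{s_j}$.

For a bounded symmetric function $\Phi(t_1,\dots,t_N)$, the average $\langle\Phi\rangle_M$ is a ratio of two $U$-statistics with integrable kernels. By the strong law for such statistics \cite[\S5.4]{Se80} it converges almost surely to $\langle\Phi\rangle$. Apply this to all powers of the bounded function $\sum_lg(t_l)$. For almost every sample, $\langle\exp(\zeta\sum_lg(t_l))\rangle_M$ then converges to the left side of (\ref{strip}), locally uniformly in $\zeta$. Restricting $g$ to finitely many points does not increase $V(g)$, so the approximants have no zeros in the strip. The limit equals $1$ at $\zeta=0$, and Hurwitz's theorem gives (\ref{strip}).
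\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Only the simplicity of the zeros remains to be shown. Let $g\in C^1(\mathbb R)$ have compact support, and put $U_\epsilon=-\beta\log|s-t|-2\epsilon g(s)g(t)$. For each of the two inequalities in (\ref{K}), the difference of the two sides is the integral of
$$
\beta(s-t)^{-2}+2\epsilon g'(s)g'(t)
$$
over a product of two disjoint arcs of $\mathbb R\cup\{\infty\}$. So $U_\epsilon$ is a convex repulsion for small $\epsilon$ of either sign. Consequently
$$
G_\epsilon(z)=\Big\langle z^{n(J)}\exp\Big(\epsilon\Big(\sum_lg(t_l)\Big)^2\Big)\Big\rangle
$$
has only real zeros, and by Rolle's theorem so do its nonzero derivatives in $z$.

Suppose $z_0<0$ is a zero of $G_0$ of order $m\ge2$. Then $\partial_z^{m-2}G_0$ has a double zero at $z_0$. It would split into a non-real pair for one sign of $\epsilon$, unless the first order perturbation vanishes at $z_0$. Thus
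$$
\partial_z^{m-2}\Big\langle z^{n(J)}\Big(\sum_lg(t_l)\Big)^2\Big\rangle\Big|_{z=z_0}=0 .
$$
Let $g\to\one_J$ pointwise and boundedly. We obtain $0=\partial_z^{m-2}(z\partial_z)^2G_0(z_0)=z_0^2G_0^{(m)}(z_0)$, a contradiction.
\end{proof}

\noindent
{\bf Remarks.}
\begin{enumerate}
\item The interval $J$ cannot be replaced by a union of two intervals. Take $N=2$ and let $\mu$ be uniform on the fourth roots of unity. The number of particles in $\{1,-1\}$ has generating function proportional to $1+2^{2-\beta/2}z+z^2$, whose zeros are not real when $\beta>2$.
\item Since $\mu$ is arbitrary, the theorems also apply after conditioning on the positions of some particles. In particular they apply to the densities of the $n$-th eigenvalue and of the $n$-th neighbour spacing from a given point, regarded as sequences in $n$.
\end{enumerate}

\section{Consequences}

\subsection{Limit theorems}

\begin{proposition}\label{Plim}
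Consider {\rm(\ref{gas})} with any convex repulsion. There is an absolute constant $C$ for which the following hold.
\begin{itemize}
\item[\rm(a)] For an interval $J$, $n(J)$ is distributed as a sum of independent Bernoulli variables, and $E_N(n;J)$ is log-concave in $n$. If $n(J)$ has mean $m$ and variance $\sigma^2>0$, then
\begin{equation}\label{lclt}
\sup_n\Big|\sigma E_N(n;J)-\frac1{\sqrt{2\pi}}e^{-(n-m)^2/2\sigma^2}\Big|\le\frac C\sigma .
\end{equation}
\item[\rm(b)] If $V(g)<\infty$ and $\sum_lg(t_l)$ has variance $\sigma^2>0$, then the distribution function of the standardized statistic differs from the standard normal one by at most $CV(g)/\sigma$.
\end{itemize}
\end{proposition}

\begin{proof}
By Theorem \ref{T1}, $\Xi_N(z;J)=\prod_k(1-p_k+p_kz)$ with $0\le p_k\le1$. Log-concavity follows from Newton's inequalities, and (\ref{lclt}) is Platonov's bound for sums of independent Bernoulli variables (see \cite{Pi97}).

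For (b) we use a theorem of Eremenko and Fryntov \cite{EF21}, which extends work of Michelen and Sahasrabudhe. If $Y$ is a bounded random variable of variance $\sigma^2$, and $\mathbb E\,e^{\zeta Y}\ne0$ for $|\Im\zeta|<\delta$, it bounds the distance in question by an absolute constant times $1/(\sigma\delta)$. By Theorem \ref{T2} we can take $\delta=2\pi/V(g)$.
\end{proof}

So the theorems of \cite{CL95,FL14} hold for intervals in every $\beta$-ensemble, under the sole condition that the variance diverges. No regularity of the weight is needed, and both $\beta$ and $\mu$ may depend on $N$.

The results pass to scaling limits. Suppose that counts $n(J_N)$ converge in distribution. Since $\Xi_N(\frac12;J_N)\le e^{-m/2}$, the means are bounded. Since $|\Xi_N(z;J_N)|\le e^{m|z-1|}$, Vitali's theorem then gives locally uniform convergence in $\mathbb C$. Hence the limiting generating function is entire with all its zeros in $(-\infty,0]$, and log-concavity and (\ref{lclt}) persist. This applies to the bulk, soft edge and hard edge limits for every $\beta>0$. In particular it gives the unimodality and the local limit theorem for the bulk scaled GOE that were anticipated in \cite{FL14}.

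\subsection{Zeros of the Selberg correlation integrals}

We return to the Selberg density, with any $\lambda>0$ and $\lambda_1,\lambda_2>-1$. Theorem \ref{T1}, with $|x-t|^{\alpha-1}$ included in $\mu$, shows that for $\alpha>0$ and $0<x<1$ the polynomial
$$
G(x,z)=\sum_{q=0}^NI_q^{(\alpha)}(x)z^{N-q}
$$
has $N$ simple negative zeros $z_k(x)$. As a function of $x$, $G$ is a solution of the scalar Fuchsian equation of \cite{FR12}. We obtain an oscillation theorem for these solutions.

\begin{proposition}\label{Posc}
\begin{itemize}
\item[\rm(a)] For $\alpha\ge2$ and $z<0$, the function $G(x,z)$ has exactly $N$ zeros in $0<x<1$, all simple.
\item[\rm(b)] For odd $\nu$ the polynomial {\rm(\ref{poly})} has exactly $N$ real zeros, all simple.
\item[\rm(c)] For every $\nu$, the segment $[0,1]$ subtends an angle of at least $\pi/\nu$ at each non-real zero of {\rm(\ref{poly})}.
\end{itemize}
\end{proposition}

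\begin{proof}
Put $\nu=\alpha-1$ and $J=(x,1)$. Up to a constant, $G(x,z)=\langle z^{n(J)}\prod_l|x-t_l|^\nu\rangle$, and we use this normalization. Fix $x$ and a zero $z=z_k(x)$. For a function $h$ put
$$
D(h)=\Big\langle z^{n(J)}\prod_l|x-t_l|^\nu\sum_lh(t_l)\Big\rangle .
$$
Then $D(\one_J)=z\partial_zG\ne0$, while $\partial_xG=D(g)$ with $g(t)=\nu/(x-t)$.

Let $h$ be either $\one_{(x,b)}$ with $x<b\le1$, or $-\one_{(a,x]}$ with $0\le a<x$. For small $\delta_1,\delta_2>0$ the function $(\pi-\delta_1)\one_J-\delta_2h$ is non-decreasing on $(0,1)$, with values in $[0,\pi-\delta_1]$. So its cyclic variation is less than $2\pi$. By Theorem \ref{T2}, with positive factors absorbed into $\mu$,
$$
\Big\langle z^{n(J)}\prod_l|x-t_l|^\nu\,e^{\zeta_1n(J)+\zeta_2\sum_lh(t_l)}\Big\rangle\ne0
$$
for small $\zeta_1,\zeta_2$ in the lower half plane. Near the origin the zero set of this function is $\zeta_1=-\zeta_2D(h)/D(\one_J)+O(\zeta_2^2)$. It follows that $D(h)/D(\one_J)\ge0$.

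Now $g$ is positive and increasing on $(0,x)$, and negative and increasing on $(x,1)$. Almost everywhere,
$$
-g=|g(1)|\one_J+\int_x^1g'(b)\one_{(x,b)}\,db-g(0)\one_{(0,x]}-\int_0^xg'(a)\one_{(a,x]}\,da ,
$$
which is a positive superposition of the functions $h$. Therefore
$$
\frac d{dx}\log|z_k(x)|=-\frac{\partial_xG}{z\,\partial_zG}\ge|g(1)|>0 .
$$
The polynomial $G$ tends to a positive multiple of $z^N$ as $x\to0$, and to a positive constant as $x\to1$. So each $z_k(x)$ runs from $0$ to $-\infty$ with nonzero derivative. No two of them coincide, and (a) follows.

For odd $\nu$, (\ref{poly}) equals $G(x,-1)$ on $(0,1)$, and it does not vanish at other real $x$. This gives (b).

For non-real $x$ let $\omega$ be the angle subtended. The function $\nu\arg(x-t)$ is monotone in $t\in(0,1)$, with cyclic variation $2\nu\omega$. By Theorem \ref{T2}, (\ref{poly}) is nonzero if $\nu\omega<\pi$, which is (c).
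\end{proof}

Part (b) proves the count of real zeros suggested by the computations of \cite{FR12}. For $\lambda=1$ it is a case of a theorem of Karlin and Szeg\H{o} \cite{KS60} on Wronskians of orthogonal polynomials. The region in (c) does not depend on $N$ or on the parameters, and the proof applies to any weight on $[0,1]$. For $\nu=1$ the argument shows that the averaged characteristic polynomial of any $\beta$-ensemble of compact support has only real zeros.

\subsection{Two applications in statistical mechanics}

Let $v\ge0$ be convex and non-increasing on $(0,\infty)$, with the inverse temperature included in $v$. The grand partition function is
$$
\Xi_L(z)=\sum_{n\ge0}Z_nz^n,\qquad Z_n=\int_{0<t_1<\dots<t_n<L}\prod_{j<k}e^{-v(t_k-t_j)}\,d\mathbf t .
$$

\begin{proposition}
All zeros of $\Xi_L$ are real and negative. The pressure $\lim_{L\to\infty}L^{-1}\log\Xi_L(z)$ exists and is analytic on $\mathbb C\setminus(-\infty,0]$.
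\end{proposition}

\begin{proof}
Take Lebesgue measure on $X=(0,L+N)$. Let $U=v(|s-t|)$ if $s,t<L$, and $U=0$ otherwise. Since $v$ is nonnegative and non-increasing, (\ref{K}) still holds. Theorem \ref{T1} with $J=(0,L)$ shows that
$$
\sum_{n=0}^N\frac{N!}{(N-n)!\,N^n}Z_nz^n=\prod_k(1+a_kz),\qquad a_k\ge0 .
$$
As $Z_n\le L^n/n!$, these polynomials converge locally uniformly to $\Xi_L$ when $N\to\infty$. This proves the first assertion.

On a compact subset of the slit plane, $|\log(1+az)|\le C\log(1+a)$ uniformly in $a\ge0$. Hence $|\log\Xi_L(z)|\le C\log\Xi_L(1)\le CL$ there. For $z>0$ the limit exists because $\Xi_{L+L'}\le\Xi_L\Xi_{L'}$, and Vitali's theorem completes the proof.
\end{proof}

No decay rate is assumed. In particular the result covers $v=\beta r^{-p}$ with $1<p\le2$, where the classical one-dimensional condition $\int^\infty rv(r)\,dr<\infty$ fails. For potentials of this kind, absence of phase transitions in other senses was shown by Papangelou \cite{Pa87} and, on the lattice, by Kerimov \cite{Ke93}.

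Although Theorem \ref{T1} is one-dimensional, it allows an interaction to be attached to every interval, and so it can encode any graph. Consider a finite connected graph on the vertices $0,\dots,m-1$, with edge couplings $\kappa_{ab}>0$. The discrete Gaussian model is the probability measure proportional to
\begin{equation}\label{DG}
\exp\Big(-\sum_{\text{edges }ab}\kappa_{ab}(h_a-h_b)^2\Big),\qquad h\in\mathbb Z^m,\quad h_0=0 .
\end{equation}

\begin{proposition}
For any vertices $a,b$, the zeros of $\mathbb E\,z^{h_a-h_b}$ in $\mathbb C\setminus\{0\}$ are real and negative. For $a\ne b$ the law of $h_a-h_b$ satisfies the local limit estimate {\rm(\ref{lclt})}.
\end{proposition}

\begin{proof}
Place $N=Lm$ particles on $M=2Lm$ sites. Let $h_a+La$ be the number of particles on the first $2La$ sites. For $a<b$, the difference $h_b-h_a$ equals $n(I)$ minus a constant, for an interval $I$. Up to one-body terms, $(h_a-h_b)^2$ is therefore the energy of the pair potential $2\cdot\one[j,k\in I]$, which satisfies (\ref{K}). So Theorem \ref{T1} applies to the lattice gas with Boltzmann factor (\ref{DG}).

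In this gas the law of $h$ is proportional to (\ref{DG}) multiplied by
$$
\prod_{a=0}^{m-1}\binom{2L}{L+h_{a+1}-h_a}\Big/\binom{2L}{L},\qquad h_m:=0 .
$$
This factor is at most $1$, and it tends to $1$ as $L\to\infty$. By dominated convergence the generating functions converge locally uniformly on $\mathbb C\setminus\{0\}$, and the probabilities and moments converge. Both assertions pass to the limit.
\end{proof}

Take a box in $\mathbb Z^2$, with its boundary identified to the vertex $0$. The rough phase is the set of temperatures at which the variance of the central height diverges with the size of the box. It is non-empty by the work of Fr\"ohlich and Spencer \cite{FS81}. Gaussian scaling limits have been proved at sufficiently high temperature by renormalization group methods \cite{BPR24}. The proposition shows that the central height obeys a central and a local limit theorem at every temperature in the rough phase.

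\end{document}
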